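\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathcal V}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fC}{\mathfrak C}
\newcommand{\eps}{\varepsilon}
\newcommand{\treg}{T^{\mathrm{reg}}}
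\newcommand{\vi}{$\mathsf{(i)}\;$}
\newcommand{\vii}{$\mathsf{(ii)}\;$}
\newcommand{\viii}{$\mathsf{(iii)}\;$}

\begin{document}

\centerline{\Large\textbf{On Hodge structures for affine Hecke algebras}}
\vskip 7mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\hskip 15mm\parbox[t]{130mm}{{\sc Abstract.} \footnotesize
An irreducible module over an affine Hecke algebra gives a local system on the complement of the discriminant in the quotient of a torus by the Weyl group. Suppose that the parameters and the central character have finite order. We show that this local system is a complex variation of Hodge structure, and we find a closed formula for its Hodge numbers. The root system is arbitrary, and the parameters may be unequal.\newline
\hphantom{x}\ We then let the parameters tend to $1$. This puts a canonical Hodge filtration on every irreducible module with real central character over a graded Hecke algebra with real parameters. The filtration is the unique solution of an extremal problem in linear algebra, and it satisfies the Hodge--Riemann relations. This is the $p$-adic counterpart of the Schmid--Vilonen conjecture. It gives a criterion for unitarity in which no Hermitian form appears.}
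\bigskip

\centerline{\sf Table of Contents}
\smallskip
\hspace{35mm}{\footnotesize\parbox[t]{100mm}{
1.\ \ {\tt Introduction}\newline
2.\ \ {\tt A result on rigid local systems}\newline
3.\ \ {\tt Limit mixed Hodge structures}\newline
4.\ \ {\tt Modules over the graded Hecke algebra}\newline
5.\ \ {\tt Unitary representations}}}

\section{Introduction}

\subsection{}
Let $R$ be a root system with Weyl group $W$, let $T$ be the corresponding torus, and put $U=\treg/W$. A finite dimensional module over the affine Hecke algebra $H_q$ is the same thing as a local system on $U$ whose monodromy around the discriminant satisfies a quadratic equation. The basic examples are the hypergeometric systems of Heckman and Opdam \cite{HO}.

In type $\mathbf A$, such a local system is obtained by restricting the mirabolic Harish-Chandra $D$-module to an open set, see \cite[\S6]{FG} and \cite{TW}. For a range of parameters, Finkelberg and Ginzburg \cite[\S5]{FG} build that $D$-module from a rank one local system by direct and inverse images. This leads one to ask for its Hodge structure, and to ask what is left of this structure for other root systems.

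Our first result (Theorem \ref{thmA}) applies to every root system and to every irreducible $H_q$-module $L$ whose parameters and weights have finite order. It says that $L$ is a variation of Hodge structure, with Hodge numbers
$$\sum_p h^p\,t^{2p}=t^{\mathrm{const}}\sum_\gamma t^{\delta(\gamma)}J_\gamma(t).$$
Here $\gamma$ runs over the weights of $L$, the polynomial $J_\gamma$ records the Jordan blocks in the generalized weight space, and $\delta(\gamma)$ is an explicit sum over the positive roots.

The second and main result (Theorem \ref{thmB}) concerns the graded Hecke algebra $\HH$, with arbitrary real parameters. Let $M$ be an irreducible $\HH$-module with real central character. We attach a real number $d(A)$ to each $W$-stable subspace $A\subset M$. It is computed from the $W$-character of $A$ and from the dimensions of the intersections of $A$ with sums of weight spaces. We show that there is a unique good filtration $F$ of $M$ that maximizes $\sum_pd(F^p)$. Moreover, the natural invariant Hermitian form on $M$ is nondegenerate on each $F^p$, and it is definite of sign $(-1)^p$ on $F^p\cap(F^{p+1})^\perp$.

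It follows that a Hermitian module is unitary if and only if a certain involution acts on $\gr^p_FM$ by $(-1)^p$ (Theorem \ref{thmC}). By the work of Barbasch and Moy, this is a statement about the Iwahori-spherical unitary dual of a $p$-adic group.

\subsection{}
For real reductive groups, Schmid and Vilonen \cite{SV} conjectured that the $c$-invariant form of \cite{ALTV} polarizes the Hodge filtration of an irreducible Harish-Chandra module. The resulting criterion for unitarity was proved by Davis and Vilonen \cite{DV}. In that setting the filtration comes from Beilinson--Bernstein localization. In ours, the role of localization is played by Cherednik's trigonometric Knizhnik--Zamolodchikov connection \cite{Ch}. The analogue of the $c$-invariant form for $\HH$ was singled out by Barbasch and Ciubotaru \cite{BC}. Signatures have been compared through a Knizhnik--Zamolodchikov functor by Shelley-Abrahamson \cite{Sh}, for rational Cherednik algebras.

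The existence part of Theorem \ref{thmA} is an application of Simpson's rigidity argument \cite{S3}, in the noncompact form made possible by \cite{S2}, \cite{JZ} and \cite{Mo}. In rank one, our formula is a special case of the known results on hypergeometric equations, see \cite{BH}, \cite{Fe}. The idea of recovering a Hodge filtration from a stability condition is due to Simpson \cite{S4}.

Our results have two limitations. The formula for the Hodge numbers of an $\HH$-module is proved for rational parameters and weights only. Also, we do not obtain a closed formula for the $W$-character of $\gr_FM$. Thus Theorem \ref{thmC} is a criterion, and not a list of the unitary modules.

\section{A result on rigid local systems}

\subsection{}\label{vhs}
Let $S$ be a nondegenerate Hermitian form on a finite dimensional space $V$. We say that a finite decreasing filtration $F$ of $V$ is \emph{polarized by $S$} if $S$ is nondegenerate on each $F^p$ and $(-1)^pS$ is positive definite on $V^p:=F^p\cap(F^{p+1})^\perp$. Then $V=\bigoplus V^p$, and $\bigoplus(-1)^pS|_{V^p}$ is called the \emph{Hodge metric}.

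A \emph{variation of Hodge structure} (VHS) is a complex local system with a flat Hermitian form and a holomorphic filtration, which satisfies Griffiths transversality and is polarized at every point. Its Higgs field is $\theta=\sum\theta_p$, where $\theta_p:\gr^p_F\to\gr_F^{p-1}\otimes\Omega^1$. Monodromy always means analytic continuation of flat sections, and small loops are counterclockwise.

We use the following standard facts, see \cite{Sc}, \cite{SS}, and \cite[\S3]{S1}.
\begin{itemize}
\item[(V1)] In a flat frame, the Hodge metric is a map to $GL_n(\C)/U_n$. Its speed along a path is a constant multiple of $|\theta|$. This map is Lipschitz for the Kobayashi pseudodistance, with a constant that depends only on $n$. In particular, on a sector of a punctured disc, the norm of a nonzero flat section lies between two powers of $|\log|z||$.
\item[(V2)] On a punctured disc, the $F^p$ extend to subbundles of Deligne's extension.
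\item[(V3)] Let the base be a domain in $\C$. If $\sigma$ is a nonvanishing holomorphic section of $\det F^p$, then $\Delta\log\|\sigma\|=-2|\theta_p|^2$. If $N\subset\gr_F$ is a $\theta$-stable holomorphic subbundle and $\sigma$ is a nonvanishing holomorphic section of $\det N$, then $\log\|\sigma\|$ is subharmonic. It is harmonic only if $N$, viewed in $\bigoplus V^p$, is a flat subbundle.
\end{itemize}

\subsection{}
Let $R\subset\ft_\R^*$ be a reduced crystallographic root system that spans $\ft_\R^*$. Let $\alpha_1,\ldots,\alpha_r$ be the simple roots, $s_1,\ldots,s_r$ the simple reflections, $Q^\vee$ the coroot lattice, and $\fC\subset\ft_\R$ the open dominant chamber. Put $T=\ft/Q^\vee$, and write $e^\alpha$ for the function $\xi\mapsto\exp 2\pi i\alpha(\xi)$. The group $W$ acts freely on $\treg=\{e^\alpha\ne1,\ \alpha\in R\}$, and we put $U=\treg/W$.

The group $\pi_1(U)$ is the affine braid group \cite{Le}. As a base point we use the tube $\ft_\R+i\fC$. For $\nu\in Q^\vee$, let $X^\nu$ be the monodromy along the segment from $\xi$ to $\xi+\nu$ in this tube. The group $\pi_1(U)$ is generated by the $X^\nu$ and by loops $T_1,\ldots,T_r$ around the images of the mirrors $\alpha_j=0$.

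Attach a number $q\in\C^\times$ to each irreducible component of the discriminant in $T/W$. The \emph{affine Hecke algebra} $H_q$ is the quotient of $\C[\pi_1(U)]$ by the relations $(\tau-q)(\tau+q^{-1})=0$, where $\tau$ is a small loop around a component. We write $q_\alpha$ and $q'_\alpha$ for the parameters of the images of the hyperplanes $\alpha=0$ and $\alpha=1$. Recall from \cite{Lu} that $H_q$ is finite over its center $\C[X]^W$, and that $\C[X]^{s_j}$ commutes with $T_j$.

A finite dimensional $H_q$-module is a sum of generalized weight spaces, $L=\bigoplus L_\gamma$, where $\gamma\in\Hom(Q^\vee,\C^\times)$. Only finitely many irreducible modules have a given weight. Given $\mu\in Q^\vee\cap\fC$, we put
\begin{equation}\label{J}
J_\gamma(t)=\sum\ (t^{m-1}+t^{m-3}+\dots+t^{1-m}),
\end{equation}
where $m$ runs over the sizes of the Jordan blocks of $X^\mu$ on $L_\gamma$.

Define a function $B$ on the unit circle by $B(1)=0$ and $B(e^{2\pi i\beta})=\beta-\frac12$ for $0<\beta<1$. For $q,q',x$ on the unit circle, put
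\begin{equation}\label{eps}
\eps_{q,q'}(x)=\sum_{u=q,\,-1/q}\ \ \sum_{u'=q',\,-1/q'}B(xuu')\ -\ 2B(x^2).
\end{equation}
The double sum always has four terms. One checks directly that
\begin{equation}\label{eps2}
\eps_{q,q'}(x)=\tfrac12\,\sgn(\Im x)\cdot\big(\sgn\Re(x-qq')+\sgn\Re(x+q/q')\big).
\end{equation}
Finally, let
$$\delta(\gamma)=\sum_{\alpha>0}\eps_{q_\alpha,q'_\alpha}\big(\gamma(\alpha^\vee)\big).$$

\begin{theorem}\label{thmA}
Assume that the parameters $q$ are roots of unity. Let $L$ be an irreducible $H_q$-module whose weights have finite order. Then

\vi The local system $L$ underlies a VHS on $U$. The filtration is unique up to a shift.

\vii The polynomials $J_\gamma$ do not depend on $\mu$. The Hodge numbers $h^p=\operatorname{rk}\gr_F^pL$ satisfy
$$\sum_p h^p\,t^{2p}\ =\ t^{c}\sum_\gamma t^{\delta(\gamma)}J_\gamma(t)$$
for some constant $c$.
\end{theorem}

\begin{example}
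In type $\mathbf A_{n-1}$, write $q^2=e^{2\pi i\kappa}$ with $0<\kappa<\frac12$. Let $z_1,\ldots,z_n$ be distinct roots of unity with $z_a/z_b\neq q^2$. Assume that the corresponding principal series has $n!$ distinct weights, so that it is irreducible. This is the generic situation of \cite[\S6.4]{FG}. Draw an arrow $a\to b$ if $0<\arg(z_a/z_b)<2\pi\kappa$. Then $h^p$ is the number of permutations $w$ for which there are exactly $p$ pairs $j<l$ with $w(j)\to w(l)$.
\end{example}

We prove part (i) in the rest of this section, and part (ii) in Section 3.

\subsection{Existence of the variation}
By a \emph{local monodromy} we mean the monodromy around a point at infinity of a smooth algebraic curve that maps to $U$.

\begin{proposition}\label{exist}
Let $L$ be an irreducible $H_q$-module such that the eigenvalues of all local monodromies have absolute value $1$. Then $L$ underlies a VHS, and the filtration is unique up to a shift.
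\end{proposition}

\begin{proof}
By \cite{JZ} and \cite[Part 5]{Mo}, an irreducible local system on $U$ has a tame pluriharmonic metric $h$ for which the residues of the Higgs field have purely imaginary eigenvalues. This metric is unique up to a scalar. Write the flat connection as $\nabla^h+\theta+\theta^\dagger$, with $\nabla^h$ unitary.

We apply the local correspondence of \cite[p.~720 and Theorem 7]{S2} on curves. It sends a parabolic weight $a$ and a residue eigenvalue $b+ic$ of the Higgs bundle to a filtration weight $-2b$ and a monodromy eigenvalue $\exp(-2\pi ia+4\pi c)$. It preserves the Jordan types of the nilpotent parts. In our case $b=0$, and the hypothesis gives $c=0$. So all residues of $\theta$ are nilpotent.

For $|t|=1$, let $L_t$ be the local system with connection $\nabla^h+t\theta+\bar t\theta^\dagger$. Its Higgs field $t\theta$ has the same local data as $\theta$. Hence every local monodromy of $L_t$ is conjugate to that of $L$. The loops around the discriminant are local monodromies, and so are the $X^\mu$ for $\mu\in Q^\vee\cap\fC$. Thus $L_t$ is an $H_q$-module whose weights lie in a finite set independent of $t$. There are only finitely many possible characters of such modules. Since the character of $L_t$ is continuous in $t$, it is constant, and $L_t\cong L$.

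Take $t$ of infinite order. By the uniqueness of $h$, an isomorphism $f:L\to L_t$ can be rescaled to an isometry. Then $f$ is parallel for $\nabla^h$, and $f\theta f^{-1}=t\theta$. As $L$ is irreducible, the eigenvalues of $f$ form a single string $\lambda t^{-p}$. The eigenbundles are the Hodge bundles of a VHS, as in \cite[\S4]{S3}. Uniqueness is \cite[Proposition 1.13]{De}.
\end{proof}

In the setting of Theorem \ref{thmA}, pull $L$ back to $\treg$ and choose a smooth toric compactification of $T$. The monodromy around each mirror and around each toric divisor is quasi-unipotent. By Kashiwara's theorem \cite{K1}, quasi-unipotence at the generic points of the boundary divisors implies that every local monodromy is quasi-unipotent. So part (i) of the theorem follows from Proposition \ref{exist}.

\section{Limit mixed Hodge structures}

\subsection{}
In this section all local monodromies are quasi-unipotent. By an \emph{admissible variation} we mean a direct summand of the complexification of a graded-polarizable admissible variation of real mixed Hodge structure \cite{K2}. A VHS $L$ becomes one after a choice of weight, since it is a summand of $L\oplus\bar L$. We may shift its two Hodge indices independently, by tensoring with a one-dimensional Hodge structure.

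A complex mixed Hodge structure has Deligne's bigrading $\bigoplus I^{a,b}$, which is functorial and compatible with tensor products. Let $\mathsf Y$ be the operator that acts on $I^{a,b}$ by $a-b$. We say that the structure is of \emph{Tate type} if $\mathsf Y=0$. This property passes to subquotients and extensions.

Let $\VV$ be an admissible variation on a curve $\Sigma$. We use the following facts from \cite{Sa}.
\begin{itemize}
\item[(M1)] The groups $H^j(\Sigma,\VV)$ carry functorial mixed Hodge structures. The evaluation map from the constant variation $H^0(\Sigma,\VV)$ to $\VV$ is a morphism.
\item[(M2)] Every morphism of mixed Hodge structures $\C\to H^1(\Sigma,\VV)$ is the class of an extension of $\C$ by $\VV$ in the category of admissible variations.
\item[(M3)] Passage to the limit mixed Hodge structure at a puncture is an exact tensor functor. The semisimple part of the local monodromy acts on the limit by automorphisms.
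\end{itemize}

\subsection{Rank one}
For $R=\mathbf A_1$, the space $U$ is $\Sigma=\C\smallsetminus\{2,-2\}$. Let $\tau,\tau',X$ be loops around $2,-2,\infty$ such that $\tau\tau'X=1$ and $X=X^{\alpha^\vee}$. Fix roots of unity $q,q'$ as the parameters of $\tau,\tau'$, and write $\eps=\eps_{q,q'}$.

For any admissible variation on $\Sigma$, we define an operator on its limit at $\infty$ by
$$\mathsf D=\mathsf Y-\eps(X_{\mathrm{ss}}),$$
where $X_{\mathrm{ss}}$ is the semisimple part of $X$. Fix a root of unity $x$. The irreducible $H_q$-modules on which the central element $X+X^{-1}$ acts by $x+x^{-1}$ will be called a \emph{block}. Each of them is a VHS, by Theorem \ref{thmA}(i).

\begin{lemma}\label{rankone}
One can shift the Hodge indices of the modules in a block so that

\vi $\mathsf D$ acts on all of them by one and the same scalar;

\vii $H^1(\Sigma,\Hom(E,E'))$ is of Tate type, for all $E,E'$ in the block.
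\end{lemma}

\begin{proof}
A block consists either of one module of dimension two, or of modules of dimension one.

\emph{Case 1: a module $E$ of dimension two.} None of $\tau,\tau',X$ is a scalar. So, at each puncture, the coinvariants of the local monodromy in $\End E$ have dimension $2$. They are of Tate type, both for a Jordan block and for distinct eigenvalues. We have an exact sequence
$$H^1(\Sigma,\End E)\to\bigoplus_{\text{punctures}}(\text{coinvariants})(-1)\to\C(-1)\to0 .$$
The first term has dimension $5$, by the Euler characteristic, and the second has dimension $6$. Hence the first map is injective, and (ii) follows.

If $x=\pm1$, then $X$ is a Jordan block. Then $\mathsf Y$ is a scalar on the limit, and (i) is clear. Let $x\ne\pm1$. The limit is pure and is the sum of the two eigenlines of $X$. Let $p(x)$ and $p(x^{-1})$ be their Hodge indices. Since $\eps(x^{-1})=-\eps(x)$, we must show that
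\begin{equation}\label{jump}
p(x)-p(x^{-1})=\eps(x).
\end{equation}

If $E$ has a single Hodge index, then it is unitary. In that case $\Tr(\tau\tau')$ lies strictly between its values $2\Re(qq')$ and $-2\Re(q/q')$ for commuting pairs. So $\eps(x)=0$ by \eqref{eps2}.

Otherwise $\gr E=E^1\oplus E^0$. At the puncture $j$, let the semisimple part of the monodromy act on the limit of $E^p$ by $\exp2\pi i\beta^p_j$. We choose the exponents so that $\varphi_j:=\beta_j^1-\beta^0_j$ lies in $[0,1)$. By Schmid's norm estimates \cite{Sc}, $E^p$ extends to a line bundle on $\mathbb P^1$ whose local generators have norm $|z|^{-\beta_j^p}$, up to powers of $|\log|z||$. Integration of the curvature gives
$$\deg E^1-\sum\beta^1_j=A,\qquad\deg E^0-\sum\beta_j^0=-A,$$
where $A>0$ by (V3). By (V1) and the inequalities $\varphi_j<1$, the Higgs field has at most simple poles. It is nonzero, so $\deg E^1-\deg E^0\le1$. On the other hand, this difference equals $2A+\sum\varphi_j>0$. Hence it equals $1$, and we obtain
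$$\sum\varphi_j<1,\qquad\sum\beta_j^1\equiv\tfrac12\Big(\sum\varphi_j-1\Big)\pmod\Z .$$
We may assume that $x=\exp2\pi i\beta^1_\infty$. The four products $xuu'$ in \eqref{eps} then have the exponents $\frac12(\varphi_\infty\pm\varphi_2\pm\varphi_{-2}-1)$, which all lie in $(-1,0)$. So the double sum equals $2\varphi_\infty$. Also, $\det X=1$ gives $2B(x^2)=2\varphi_\infty-1$. Thus $\eps(x)=1$, which proves \eqref{jump}.

\emph{Case 2: modules of dimension one.} Let $K$ be a unitary local system of rank one and type $(0,0)$ on $\Sigma$, with local monodromies $m_j$. We claim that $\mathsf Y$ acts on $H^1(\Sigma,K)$ by $2\sum B(m_j)$.

If some $m_j$ equals $1$, then $H^1$ has type $(1,1)$ and the sum vanishes. Otherwise write $m_j=\exp 2\pi i\beta_j$ with $0<\beta_j<1$, so that $\sum\beta_j$ is $1$ or $2$. Then $H^1$ is a line of weight one. It has type $(1,0)$ exactly when $K$ has a nonzero square integrable holomorphic $1$-form. In a coordinate for which all punctures $z_j$ are finite, such a form is a polynomial multiple of $\prod(z-z_j)^{-\beta_j}dz$. It exists if and only if $\sum\beta_j=2$. This proves the claim.

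Let $\tau,\tau'$ act on $E$ by $u,u'$. We may assume that $x=(uu')^{-1}$. The block contains at most one other module $E'$, on which $\tau,\tau'$ act by $-1/u,-1/u'$. Shift the indices so that $\mathsf Y|_E-\mathsf Y|_{E'}$ equals the integer $2\eps(x)$. Then (i) holds.

The local monodromies of $\Hom(E,E')$ are $-u^{-2}$, $-u'^{-2}$ and $x^{-2}$. The four products in \eqref{eps} are $1$, $-u^{-2}$, $-u'^{-2}$ and $x^2$. Hence $\sum B(m_j)=\eps(x)$, and the claim shows that $H^1(\Sigma,\Hom(E,E'))$ is of Tate type. The same holds with $E$ and $E'$ exchanged. Finally, $H^1(\Sigma,\C)$ is of Tate type.
\end{proof}

\begin{proposition}\label{commute}
Let $\VV$ be an admissible variation on $\Sigma$ whose underlying local system is an $H_q$-module. Then $\mathsf D$ commutes with the action of $\pi_1(\Sigma)$ on the limit of $\VV$ at $\infty$.
\end{proposition}

\begin{proof}
Fix a block, normalized as in Lemma \ref{rankone}. Call an admissible variation \emph{balanced} if it is an iterated extension of variations $H\otimes E$, where $E$ is in the block and $H$ is a constant mixed Hodge structure of Tate type. Its monodromy need not satisfy the Hecke relations. If $P$ is balanced, then $\mathsf D$ is a scalar on its limit. Also, $H^1(\Sigma,\Hom(P,E))$ is of Tate type, by the long exact sequences.

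We claim that every local system $K$ with composition factors in the block is a quotient of the underlying local system of a balanced variation. We argue by induction on the length. Let $E\subset K$ be irreducible, and choose a balanced $P$ that surjects onto $K/E$. Put $H=H^1(\Sigma,\Hom(P,E))$. By (M2), the identity of $H$ is the class of an extension of admissible variations
$$0\to H^*\otimes E\to P'\to P\to0 .$$
The variation $P'$ is balanced. Every extension of $P$ by $E$, as local systems, is a pushout of $P'$. Hence the map $P'\to P\to K/E$ lifts to $K$, and $P'\oplus E$ surjects onto $K$. This proves the claim.

Now let $K$ be the summand of the $H_q$-module $\VV$ that belongs to our block, and let $P$ be a balanced variation that surjects onto $K$. The evaluation map
$$H^0(\Sigma,\Hom(P,\VV))\otimes P\longrightarrow\VV$$
has image $K$. It is a morphism of admissible variations by (M1), so it commutes with $\mathsf D$ on the limits. On the source, $\mathsf D$ equals $\mathsf Y\otimes1$ plus a scalar, and this commutes with $\pi_1(\Sigma)$. Hence $\mathsf D$ commutes with $\pi_1(\Sigma)$ on the limit of $K$. It remains to sum over the blocks.
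\end{proof}

\subsection{Proof of Theorem \ref{thmA}(ii)}
Identify $L$ with the space of flat sections on the tube $\ft_\R+i\fC$. The Hodge filtration becomes a family $F(\xi)$ of filtrations of $L$, with $F(\xi+\nu)=X^{-\nu}F(\xi)$. Let $N_\nu$ be the logarithm of the unipotent part of $X^\nu$, extended linearly to $\nu\in\ft$.

For a sufficiently divisible $n$, the functions $\exp(2\pi i\alpha_j/n)$ map the tube onto a product of punctured discs, on which $L$ has unipotent monodromy. By \cite{Sc} and \cite{CK}, the limit
$$F_\infty=\lim\ \exp(N_\xi)F(\xi),\qquad\Im\alpha_1(\xi),\ldots,\Im\alpha_r(\xi)\to\infty,$$
exists, and the monodromy filtration $\mathsf W$ of $N_\mu$ is independent of $\mu\in\fC$. Together they define a mixed Hodge structure on $L$. The $N_\nu$ have type $(-1,-1)$, and each $L_\gamma$ is a substructure. In particular, $J_\gamma$ does not depend on $\mu$.

Let $\boldsymbol\delta$ be the operator that acts on $L_\gamma$ by $\delta(\gamma)$. The operator $\mathsf Y-\boldsymbol\delta$ commutes with all the $X^\nu$. We show that it commutes with $T_j$.

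Write $\alpha=\alpha_j$. Specialize $L$ along the toric divisors $\exp(2\pi i\alpha_l/n)=0$, for $l\neq j$. The only mirror that meets their intersection is $e^\alpha=1$. The result is an admissible variation on $\{e^\alpha\neq1\}/\langle s_j\rangle$, see \cite{K2} and \cite[2.30, 3.27]{Sa}. Its monodromy is the restriction of $L$ to the subgroup generated by $T_j$ and the $X^\nu$. Its weight filtration $\mathsf W'$ is the monodromy filtration of $N_\nu$, for $\nu$ in the interior of the wall $\alpha=0$ of $\fC$. Its Hodge filtration is
$$F'(\xi)=\lim_{s\to\infty}\exp(N_{is\nu})F(\xi+is\nu).$$
Restrict this variation to the image of the line $\C\alpha^\vee$. We obtain an admissible variation $\VV$ on $\Sigma$, which is a module over the rank one Hecke algebra with parameters $q_\alpha,q'_\alpha$.

The limit of $\VV$ at $\infty$ is the mixed Hodge structure above. Indeed, $\exp(N_\xi)F'(\xi)$ depends only on $\alpha(\xi)$, and it tends to $F_\infty$ as $\Im\alpha(\xi)\to\infty$. Next, let $\omega$ be the fundamental coweight dual to $\alpha$. By \cite{CK}, $\mathsf W$ is the monodromy filtration of $N_{2\omega}$ relative to $\mathsf W'$. The difference $\alpha^\vee-2\omega$ lies in $\ker\alpha$, so $N_{\alpha^\vee}-N_{2\omega}$ lowers both $\mathsf W$ and $\mathsf W'$ by $2$. Hence $\mathsf W$ is also the relative monodromy filtration of $N_{\alpha^\vee}$.

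Write $\delta(\gamma)=\eps_{q_\alpha,q'_\alpha}(\gamma(\alpha^\vee))+\delta'(\gamma)$, so that $\mathsf Y-\boldsymbol\delta=\mathsf D-\boldsymbol\delta'$. The operator $\mathsf D$ commutes with $T_j$, by Proposition \ref{commute}. The function $\delta'$ is $s_j$-invariant, because $s_j$ permutes the positive roots other than $\alpha$. Since $T_j$ preserves $L_\gamma+L_{s_j\gamma}$, it commutes with $\boldsymbol\delta'$ too.

By Schur's lemma, $\mathsf Y-\boldsymbol\delta$ is a scalar. So, on the summands $I^{a,b}$ of $L_\gamma$, the difference $a-b$ equals $\delta(\gamma)$ plus a constant independent of $\gamma$. The generating function of $a+b$ on $L_\gamma$ is $J_\gamma(t)$ times a fixed power of $t$. Since $2a=(a-b)+(a+b)$ and $h^a=\sum_b\dim I^{a,b}$, the formula follows.\qed

\section{Modules over the graded Hecke algebra}

\subsection{}
Let $k:R\to\R$ be a $W$-invariant function. The \emph{graded Hecke algebra} $\HH$, see \cite{Lu}, is generated by $\C[W]$ and $\operatorname{Sym}\ft$, with the relations
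$$s_j\,x-s_j(x)\,s_j=k_{\alpha_j}\alpha_j(x),\qquad x\in\ft .$$
We put
$$\Omega_x=\tfrac12\sum_{\alpha>0}k_\alpha\,\alpha(x)\,s_\alpha,\qquad\tilde x=x-\Omega_x .$$
Then $w\tilde xw^{-1}=\widetilde{w(x)}$ for all $w\in W$.

\textbf{In the rest of the paper, $M$ is an irreducible $\HH$-module with real central character.} Thus $M=\bigoplus M_\gamma$ is a sum of generalized weight spaces for $\ft$, with $\gamma\in\ft^*_\R$.

A Hermitian form on $M$ is called \emph{$\bullet$-invariant} if $W$ acts by isometries and $\ft_\R$ acts by self-adjoint operators, cf.\ \cite{BC}. A nonzero such form is nondegenerate, and it is unique up to a real factor. A finite decreasing filtration $F$ of $M$ is called \emph{good} if each $F^p$ is $W$-stable and $\ft\cdot F^p\subset F^{p-1}$. Then $\gr_FM$ is a graded module over $\operatorname{Sym}\ft\rtimes W$.

Fix $\mu\in\fC$. Let $M_{\le c}$ and $M_{<c}$ be the sums of the $M_\gamma$ with $\gamma(\mu)\le c$ and $\gamma(\mu)<c$. For a $W$-stable subspace $A\subset M$, we define
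\begin{equation}\label{d}
\wt A=\sum_{c\in\R}c\cdot\dim\frac{A\cap M_{\le c}}{A\cap M_{<c}},\qquad d(A)=\Tr(\Omega_\mu|_A)-\wt A .
\end{equation}
There is no nonzero $W$-invariant linear function on $\ft$. Therefore
\begin{equation}\label{trace}
\Tr(\Pi\,\tilde x)=0\qquad\text{for all } x\in\ft \text{ and } \Pi\in\End_W(M).
\end{equation}
In particular, $d(M)=-\Tr\tilde\mu=0$. So the sum $\sum_pd(F^p)$ is finite for any good filtration $F$.

\begin{theorem}\label{thmB}
\vi Up to a shift, there is a unique good filtration $F$ of $M$ for which $\sum_p d(F^p)$ is maximal. It does not depend on $\mu$.

\vii The module $M$ has a nondegenerate $\bullet$-invariant form $S$. With a suitable choice of sign, $S$ polarizes $F$. It also polarizes $\exp(\eta)F$, for every $\eta\in\fC$.

\viii Assume that the numbers $k_\alpha$ and $\gamma(\alpha^\vee)$ are rational. Then, for some constant $c$,
$$\sum_p\dim\gr^p_FM\cdot t^{2p}=t^c\sum_\gamma t^{\delta(\gamma)}J_\gamma(t),\qquad
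\delta(\gamma)=\sum_{\alpha>0}\sgn\gamma(\alpha^\vee)\cdot\frac{1+\sgn\big(|k_\alpha|-|\gamma(\alpha^\vee)|\big)}2 .$$
Here $J_\gamma$ is defined as in \eqref{J}, by the Jordan blocks of $\mu$ on $M_\gamma$.
\end{theorem}

We call $F$ the \emph{Hodge filtration} of $M$.

\begin{example}\label{exA1}
Let $R=\mathbf A_1$, $k>0$ and $\mu=\alpha^\vee$. Let $M$ be the principal series on which $\mu$ has eigenvalues $\pm a$, where $0\le a\ne k$. The trivial $W$-type has $d=k-a$, and the sign type has $d=-k-a$. If $a<k$, the Hodge filtration has two steps, and $F^1$ is the spherical line. If $a>k$, it has one step.
\end{example}

\begin{example}
Let $k=1$, and let $M$ be an irreducible principal series with a regular dominant rational weight $\gamma$. The positive coroots with $\gamma(\alpha^\vee)<1$ define a regular semisimple Hessenberg variety. By part (iii) and \cite{DPS}, the Hodge numbers of $M$ are the even Betti numbers of this variety.
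\end{example}

The proof of Theorem \ref{thmB} occupies the rest of this section.

\subsection{The Knizhnik--Zamolodchikov connection}
Let $\hbar>0$ be small. On the trivial bundle over $\treg$ with fiber $M$, consider the connection
\begin{equation}\label{KZ}
\nabla=d-\hbar\Big(2\pi i\,d\xi-\sum_{\alpha>0}k_\alpha\,s_\alpha\,d\log(1-e^\alpha)\Big).
\end{equation}
Here $\xi\in\ft$ acts on $M$ through $\HH$. This connection is flat and $W$-equivariant \cite{Ch}. It defines a local system $L_\hbar$ on $U$, which is an $H_q$-module for $q_\alpha=q'_\alpha=e^{-\pi i\hbar k_\alpha}$.

The residues of \eqref{KZ} are small, so there is no resonance. Hence the flat sections on the tube have the form
$$\xi\mapsto\Phi_\hbar(\xi)\exp(2\pi i\hbar\,\xi)\,v,\qquad v\in M.$$
Here $\Phi_\hbar$ is holomorphic in $\hbar$ and in $(e^{\alpha_1},\ldots,e^{\alpha_r})$ on the unit polydisc. It equals $1$ at the center of the polydisc, and $\Phi_0=1$. We identify $L_\hbar$ with $M$ by means of $v$, and call this the \emph{flat frame}. In this frame,
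\begin{equation}\label{mon}
X^\nu=\exp(2\pi i\hbar\,\nu),\qquad\lim_{\hbar\to0}T_j=s_j .
\end{equation}

\begin{lemma}
For small $\hbar$, the local system $L_\hbar$ is irreducible and underlies a VHS.
\end{lemma}

\begin{proof}
For $\nu$ in a fixed basis of $Q^\vee$, the operator $\nu$ is a polynomial in $X^\nu$. These operators and the $s_j$ generate $\End M$. Generation is an open condition, so $L_\hbar$ is irreducible by \eqref{mon}.

It remains to check the hypothesis of Proposition \ref{exist}. After a ramified base change, a punctured disc in $U$ lifts to $\treg$. Applying an element of $W$, we may assume that $e^\alpha$ has order $\alpha(\nu)$ at the puncture, where $\nu$ is dominant. The residue of \eqref{KZ} is then
$$-\hbar\Big(\nu-\sum_{\alpha>0}k_\alpha n_\alpha s_\alpha\Big),$$
where $n_\alpha$ is the order of $1-e^\alpha$. We have $n_\alpha=0$ unless $\alpha(\nu)=0$. Hence the sum commutes with $\nu$. Its eigenvalues are real, since it is self-adjoint for a $W$-invariant inner product. The eigenvalues of $\nu$ are real too. So the monodromy has eigenvalues of absolute value $1$.
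\end{proof}

\begin{lemma}\label{const}
For small $\hbar$, the following holds.

\vi The Hodge filtration of $L_\hbar$ is constant in the trivialization \eqref{KZ}. It is given by a good filtration $F_\hbar$ of $M$.

\vii Fix $\lambda\in Q^\vee\cap\fC$, and restrict $L_\hbar$ to the curve $\xi=(t+is)\lambda$. Then
$$\int_0^1\!\int_\R|\theta|^2\,ds\,dt\le C\hbar,$$
where $C$ does not depend on $\hbar$.
\end{lemma}

\begin{proof}
Restrict $L_\hbar$ to a curve $\xi=\xi_0+\zeta\lambda$, and put $z=e^{2\pi i\zeta}$. Then \eqref{KZ} becomes a Fuchsian system on $\mathbb P^1$, with poles at $\infty$ and at some points $z_1,\ldots,z_l$. The number $l$ is bounded and the residues are $O(\hbar)$, both uniformly in $\xi_0$. By (V1), near $z_j$ the Hodge metric differs from a constant metric by factors that lie between $|z-z_j|^{C\hbar}$ and $|z-z_j|^{-C\hbar}$. The same holds at $\infty$.

By (V2), the subbundle $F^p$ defines a map from $\mathbb P^1$ to a Grassmannian. Let $m\ge0$ be its degree, and let $\sigma(z)$ be a polynomial Pl\"ucker vector of degree $m$ without zeros. By (V3), the function
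$$u=\log\|\sigma\|-C'\hbar\sum_j\log|z-z_j|$$
is superharmonic away from the $z_j$. For a suitable $C'$ it is bounded below near these points, so it extends to a superharmonic function on $\C$. At infinity we have $u\ge(m-C''\hbar)\log|z|-O(1)$. Jensen's formula now gives
$$m+\frac1\pi\int|\theta_p|^2\ \le\ C''\hbar .$$
Summation over $p$ proves (ii). For small $\hbar$, we also get $m=0$.

Thus $F^p$ is constant in the direction $\lambda$. Finitely many such $\lambda$ span $\ft$, so $F^p$ is constant. It is $W$-stable because it is pulled back from $U$. Griffiths transversality for \eqref{KZ} then says that $\ft\cdot F^p\subset F^{p-1}$.
\end{proof}

\subsection{Passage to the limit}

\begin{proposition}\label{limit}
There are a nondegenerate $\bullet$-invariant form $S$ and a good filtration $F$ of $M$ such that $S$ polarizes $\exp(\eta)F$ for all $\eta\in\fC\cup\{0\}$. The filtration $F$ is the limit of the $F_\hbar$ along a sequence of rational numbers $\hbar\to0$.
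\end{proposition}

\begin{proof}
Let $S_\hbar$ be the polarization of $L_\hbar$ in the flat frame, scaled to have norm $1$. The Hodge numbers of $L_\hbar$ have no gaps, since $L_\hbar$ is irreducible. So, after a shift of indices and along a sequence of rational $\hbar\to0$, we may assume that they are constant, that $F_\hbar\to F$, and that $S_\hbar\to S\ne0$. The filtration $F$ is good. By \eqref{mon}, the form $S$ is $\bullet$-invariant, hence nondegenerate.

In the flat frame, the Hodge filtration at a point $\xi$ of the tube is $\exp(-2\pi i\hbar\xi)\Phi_\hbar(\xi)^{-1}F_\hbar$. Fix $\lambda\in Q^\vee\cap\fC$. At the point $i\lambda$ this filtration tends to $F$. At the point $i\eta/2\pi\hbar$ it tends to $\exp(\eta)F$. Let $h_\hbar(\xi)$ be the Hodge metric. It suffices to show that, at these points, $h_\hbar$ stays in a compact set of positive definite metrics. Indeed, the Hodge decompositions then converge along a subsequence, and the limit is polarized by $S$.

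First we compare the metrics at the different points. By Lemma \ref{const}(ii), there is $t\in[0,1]$ such that the integral of $|\theta|^2$ along the segment $(t+is)\lambda$, $1\le s\le1/\hbar$, is at most $C\hbar$. By the Cauchy--Schwarz inequality, the integral of $|\theta|$ along this segment is at most $\sqrt C$. The Kobayashi distance of the tube is invariant under real translations and under dilations. So (V1) shows that the three metrics
$$h_\hbar(i\lambda),\qquad h_\hbar(i\lambda/\hbar),\qquad h_\hbar(i\eta/2\pi\hbar)$$
stay at a bounded distance from each other.

Next we bound some operators. The $T_j$ are represented by fixed loops based at $i\lambda$. By (V1), they have bounded norm for $h_\hbar(i\lambda)$. Fix a small $c>0$, let $n=\lfloor c/\hbar\rfloor$, and let $\nu$ run over a basis of $Q^\vee$. The Kobayashi distance from $i\lambda/\hbar$ to $i\lambda/\hbar+n\nu$ is bounded. Hence $X^{n\nu}$ has bounded norm for $h_\hbar(i\lambda/\hbar)$, and so for $h_\hbar(i\lambda)$.

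The operators $T_j$ and $X^{n\nu}$ tend to $s_j$ and $\exp(2\pi ic\nu)$, and these generate $\End M$. So any fixed operator on $M$ is a combination, with bounded coefficients, of a fixed finite set of monomials in the $T_j$ and $X^{n\nu}$. Therefore every fixed operator has bounded norm for $h_\hbar(i\lambda)$. This means that the metrics $h_\hbar(i\lambda)$ stay in a compact set, up to scalars. Finally, $\det h_\hbar=|\det S_\hbar|$ tends to $|\det S|\ne0$, so the scalars are bounded above and below.
\end{proof}

\subsection{Stability}
Let $S$ and $F$ be as in Proposition \ref{limit}, and let $\mu\in\fC$ be arbitrary. For $W$-stable subspaces $A'\subset A$ of $M$, put $d(A/A')=d(A)-d(A')$. For a graded $W$-stable subspace $N=\bigoplus A^p/F^{p+1}$ of $\gr_FM$, put $d(N)=\sum d(A^p/F^{p+1})$.

\begin{lemma}\label{stable}
If $N$ is a nonzero proper graded $\operatorname{Sym}\ft\rtimes W$-submodule of $\gr_FM$, then $d(N)<0$.
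\end{lemma}

\begin{proof}
For real $t$, the operator $\exp(-it\mu)$ is an isometry of $S$. So the filtrations $\exp(-i\zeta\mu)F$ are polarized for $\Im\zeta\ge0$. They form a VHS on a neighborhood of the closed upper half plane, with constant fiber $M$. The subbundle $\exp(-i\zeta\mu)N$ of the associated graded bundle is holomorphic and $\theta$-stable.

Let $\sigma$ generate $\det N$. The function $\log\|\exp(-i\zeta\mu)\sigma\|$ depends only on $s=\Im\zeta$. Call it $u(s)$. It is convex by (V3).

Use the Hodge decomposition at $s=0$ to view $N$ as a subspace of $M$. Let $\Pi$ be the projection onto $N$ that is orthogonal for the Hodge metric. It commutes with $W$. For $v\in M^p$, the square of the norm of the class of $\exp(s\mu)v$ is
$$(-1)^pS(v+2s\mu v,\,v)+O(s^2).$$
Together with \eqref{trace}, this gives $u'(0)=\Re\Tr(\Pi\mu)=\Tr(\Omega_\mu|_N)$.

As $s\to\infty$, the Hodge metric on $M$ differs from a fixed metric by at most a power of $s$, by (V1). For a subspace $A$ and a fixed metric, $\exp(s\mu)$ multiplies the norm of a generator of $\det A$ by $\exp(s\wt A+O(\log s))$. Hence
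$$u(s)=s\sum_p(\wt A^p-\wt F^{p+1})+O(\log s).$$
Thus $d(N)=u'(0)-u'(\infty)\le0$.

Suppose that $d(N)=0$. Then $u$ is affine. By (V3), our subbundle is flat, so it is the constant subspace $N\subset M$. Real translations of $\zeta$ show that $N$ is stable under $\exp(-it\mu)$, and hence under $\mu$. It is also $W$-stable, so it is stable under all $\widetilde{w(\mu)}$. The vectors $w(\mu)$ span $\ft$. So $N$ is an $\HH$-submodule of $M$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}\label{proofB}
For subspaces $A,A'\subset M$ and any $c$, we have
$$\dim\big((A+A')\cap M_{\le c}\big)+\dim\big(A\cap A'\cap M_{\le c}\big)\ \ge\ \dim(A\cap M_{\le c})+\dim(A'\cap M_{\le c}).$$
Hence $\wt(A+A')+\wt(A\cap A')\le\wt A+\wt A'$. For $W$-stable subspaces, this reads
\begin{equation}\label{super}
d\big(A/(A\cap A')\big)\ \le\ d\big((A+A')/A'\big).
\end{equation}

Let $F$ be as in Proposition \ref{limit}, indexed so that $F^0=M$. Let $G$ be any good filtration. For $j\in\Z$, put
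$$N_j^p=\big((G^{p+j}\cap F^p)+F^{p+1}\big)/F^{p+1},\qquad N_j=\bigoplus_pN_j^p .$$
Each $N_j$ is a graded submodule of $\gr_FM$. By \eqref{super}, we have $d(G^m)\le\sum_pd(N^p_{m-p})$.

Choose $n$ so large that $G^{-n}=M$ and $N_{-n}=\gr_FM$, and sum over $m\ge-n$. We get
$$\sum_md(G^m)\ \le\ \sum_{j\ge-n}d(N_j)+\sum_p p\cdot d(\gr^p_FM)\ =\ \sum_{j\ge-n}d(N_j)+\sum_pd(F^p).$$
By Lemma \ref{stable}, all $d(N_j)\le0$. So $F$ attains the maximum. If $G$ attains it too, then each $N_j$ is $0$ or $\gr_FM$. This means that $G$ is a shift of $F$. The filtration $F$ was constructed without reference to $\mu$. This proves parts (i) and (ii).

In the setting of part (iii), the module $L_\hbar$ satisfies the hypotheses of Theorem \ref{thmA} for rational $\hbar$. For small $\hbar$, its weight spaces and Jordan blocks are those of $M$, by \eqref{mon}. Put $x=e^{2\pi i\hbar\gamma(\alpha^\vee)}$ and $q=q'=e^{-\pi i\hbar k_\alpha}$ in \eqref{eps2}. This gives the stated expression for $\delta$. Since $F$ and $F_\hbar$ have the same Hodge numbers, part (iii) follows.\qed

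\begin{remark}\label{alg}
The Hodge filtration can be found in finitely many steps, as in \cite{S4}. Start from any good filtration $G$, for instance the one with a single step. Suppose that $\gr_GM$ has a graded submodule $N=\bigoplus A^p/G^{p+1}$ with $d(N)>0$. Replace each $G^{p+1}$ by $A^p$. The new filtration is good, and $\sum d(G^p)$ has increased by $d(N)$.

A good filtration of an irreducible module has no gaps, so this sum takes only finitely many values. Hence the process stops. When it does, the inequality of \S\ref{proofB} shows that $G$ is the Hodge filtration.
\end{remark}

\section{Unitary representations}

\subsection{}
A Hermitian form on $M$ is called \emph{$*$-invariant} if $W$ acts by isometries and the operators $\tilde x$, for $x\in\ft_\R$, are skew-adjoint. The module $M$ is \emph{Hermitian} if it has a nonzero such form. It is \emph{unitary} if it has a positive definite one.

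Let $w_0\in W$ be the longest element. Compose the diagram automorphism $-w_0$ of $\HH$ with conjugation by $w_0$. The result is an involution $\vartheta$ of $\HH$ such that
$$\vartheta(w)=w,\qquad\vartheta(\tilde x)=-\tilde x .$$
It plays the role of the Cartan involution. By Theorem \ref{thmB}, $M$ has a $\bullet$-invariant form $S$. So $M$ is Hermitian if and only if there is an operator $\Theta$ on $M$ with $\Theta^2=1$ and $\Theta a\Theta=\vartheta(a)$ for all $a\in\HH$. This operator is unique up to sign. If $w_0=-1$, one can take $\Theta=w_0$.

\begin{theorem}\label{thmC}
Let $M$ be a Hermitian irreducible $\HH$-module with real central character, and let $F$ be its Hodge filtration. Then

\vi The involution $\Theta$ preserves $F$.

\vii Up to a sign, the signature of the $*$-invariant form, as a virtual representation of $W$, is
$$\sum_p(-1)^p\Big(\big[(\gr^p_FM)^{\Theta=1}\big]-\big[(\gr_F^pM)^{\Theta=-1}\big]\Big).$$

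\viii The module $M$ is unitary if and only if one of $\pm\Theta$ acts on $\gr^p_FM$ by $(-1)^p$, for all $p$.
\end{theorem}

\begin{proof}
Take $\mu\in\fC$ with $-w_0\mu=\mu$. Then $\vartheta(\mu)=w_0\,\mu\,w_0$ in $\HH$, so $w_0\Theta$ commutes with $\mu$. For a $W$-stable subspace $A$ we have $\Theta A=w_0\Theta A$, and hence $\wt\Theta A=\wt A$. Also, $\Theta$ commutes with $W$. So $d(\Theta A)=d(A)$. The filtration $\Theta F$ is good, so it is a shift of $F$ by Theorem \ref{thmB}(i). The shift is zero, by dimensions. This proves (i).

The form $S(\Theta u,\Theta v)$ is $\bullet$-invariant, so it equals $\pm S(u,v)$. The sign is $+$, because $S$ is definite on the smallest nonzero $F^p$. Hence $\Theta$ preserves the Hodge decomposition $M=\bigoplus M^p$, and $S(\Theta u,v)$ is a $*$-invariant Hermitian form. The eigenspaces of $\Theta$ in the $M^p$ are orthogonal for this form. By Theorem \ref{thmB}(ii), it is definite of sign $\pm(-1)^p$ on the $(\pm1)$-eigenspace in $M^p$. Parts (ii) and (iii) follow.
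\end{proof}

By \eqref{d} and Remark \ref{alg}, the condition in part (iii) can be checked without constructing any Hermitian form. In Example \ref{exA1}, it gives the complementary series $0\le a<k$.

\subsection{}
Let $G$ be a split adjoint group over a $p$-adic field. The irreducible representations of $G$ that have an Iwahori-fixed vector and a real infinitesimal character correspond to the irreducible modules with real central character over a graded Hecke algebra with $k=1$. Barbasch and Moy \cite{BM1}, \cite{BM2} proved that this correspondence preserves the properties of being Hermitian and of being unitary. We obtain

\begin{corollary}
Let $\pi$ be an irreducible Hermitian representation of $G$ that has an Iwahori-fixed vector and a real infinitesimal character, and let $M$ be the corresponding $\HH$-module. Then $\pi$ is unitary if and only if one of $\pm\Theta$ acts on each $\gr^p_FM$ by $(-1)^p$.\qed
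\end{corollary}

Setting $t=e^{\pi i/2}$ in Theorem \ref{thmB}(iii), we also get a numerical test.

\begin{corollary}
In the setting of Theorem \ref{thmB}(iii), the signature of the $\bullet$-invariant form on $M$ has absolute value $\big|\sum_\gamma e^{\pi i\delta(\gamma)/2}J_\gamma(i)\big|$. If $w_0=-1$ and $M$ is unitary, then this number equals $|\Tr(w_0|_M)|$.\qed
\end{corollary}

\end{document}
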